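\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Sparse approximate inverses\\ and numerical algorithms for all SDD matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse of a symmetric diagonally dominant (SDD) matrix need not have any sparse spectral approximation. We prove that it is always approximated by a product of two sparse matrices. For every $n\times n$ SDD matrix $A$ with $m$ nonzero entries, there are matrices $X$ and $Y$ with $\tO(1/\epsilon^2)$ nonzeros in \emph{each row}\footnote{The notation $\tO$ hides factors polynomial in $\log(nU)$, where $U$ is the ratio of the largest to the smallest edge weight. Section~\ref{sec:sdd} defines $U$ for an SDD matrix. All algorithms are randomized and succeed with high probability.} such that $XY^T$ is symmetric and
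$$(1-\epsilon)\,b^TA^+b\;\le\; b^TXY^Tb\;\le\;(1+\epsilon)\,b^TA^+b$$
for all $b$ in the range of $A$. They can be found in $\tO(mn)$ time. In $\tO(m)$ time we find a single matrix $Z$, with $\tO(1)$ nonzeros in each row, such that $ZZ^T$ approximates $A^+$ within a factor of $\tO(1)$.

The construction also gives faster algorithms for two basic problems. For any weighted graph, we build in $\tO(m/\epsilon)$ time an oracle that reports any effective resistance within $1\pm\epsilon$ in $\tO(1)$ time. Such a bound was known for expanders. We also solve Laplacian systems in $\tO(\sqrt n+D)$ rounds on a CONGEST network of diameter $D$, which is optimal up to logarithmic factors.
\end{abstract}

\section{Introduction}

Spectral sparsification replaces a graph Laplacian $L$ by a sparse matrix with almost the same quadratic form \cite{ST04,SS11}. Many algorithms, however, need the pseudoinverse $L^+$. Effective resistances, electrical flows and solutions of linear systems are all read off from it, and it is dense even when the graph is a path.

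Two compact representations of $L^+$ are in general use. The first is the embedding of Spielman and Srivastava \cite{SS11}, which gives each vertex a vector of $O(\log n/\epsilon^2)$ numbers. Koutis, Levin and Peng \cite{KLP12} obtained their faster sparsification algorithms by computing this embedding more cheaply, or by substituting coarser estimates for it. The embedding is local: the value $b^TL^+b$ is estimated from the vectors of the vertices in the support of $b$. But it has low rank, so it annihilates some nonzero $b$ and cannot serve as a preconditioner.

The second representation is a solver, such as a preconditioning chain \cite{ST04,KMP11,JS21}, a product of many sparse matrices \cite{PS14}, or a sparse Cholesky factorization \cite{KLPSS16}. A solver works for every $b$, but it is not local. A single nonzero of $b$ may spread through the whole structure.

Numerical analysts have long sought preconditioners with both properties, under the name of factorized sparse approximate inverses \cite{KY93}. For discretized elliptic equations, multilevel and wavelet methods provide such representations \cite{BPX90,BCR91,SKO21}. Their analyses rely on low-dimensional geometry. For arbitrary graphs, row-sparse approximators are known for the congestion of flows \cite{Rac02,She13} and for their total length \cite{RGHZL22}. These are the $\ell_\infty$ and $\ell_1$ counterparts of the electrical energy $b^TL^+b$.

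This raises the question studied here: does every SDD matrix have a representation of its inverse that is both local and valid for all vectors? We show that it does.
\begin{itemize}
\item In $\tO(m)$ time we compute a matrix $Z$ with $\tO(1)$ nonzeros per row such that $ZZ^T$ is within a factor of $\tO(1)$ of $A^+$ (Theorem~\ref{th:precond}).
\item In $\tO(mn)$ time we compute matrices $X,Y$ with $\tO(1/\epsilon^2)$ nonzeros per row such that $XY^T$ is within $1\pm\epsilon$ of $A^+$ (Theorem~\ref{th:main}).
\end{itemize}
Two factors are necessary, since a single matrix within a factor $\kappa$ of $A^{-1}$ may need $\Omega(n^2/\kappa)$ nonzeros (Lemma~\ref{lem:lower}). To our knowledge, even the existence of $Z$, or of $X$ and $Y$, is new for general graphs.

\subsection*{Applications in numerical algorithms}

\emph{Solving in time proportional to the input and output.} Once $X$ and $Y$ are known, changing an entry of $b$ takes $\tO(1/\epsilon^2)$ worst-case time. So does reading an entry of an $\epsilon$-approximate solution of $Ax=b$ (Corollary~\ref{cor:local}). The guarantee holds for all right-hand sides at once, so they may be chosen adaptively.

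\emph{Effective resistances.} The resistances of all edges of a general graph could be approximated within $1\pm\epsilon$ in time $\tO(m/\epsilon^2)$ \cite{SS11}, $\tO(n^2/\epsilon)$ \cite{JS18}, or $m^{1+o(1)}/\epsilon^{1.5}$ \cite{CGP18}. For expanders, Dwaraknath, Karmarkar and Sidford \cite{DKS23}, following Li and Sachdeva \cite{LS23}, obtained an all-pairs oracle with $\tO(m/\epsilon)$ preprocessing time, $\tO(n/\epsilon)$ space and $\tO(1)$ query time. Theorem~\ref{th:oracle} attains these three bounds on every weighted graph.

\emph{Distributed solvers.} Forster et al.\ \cite{FGL21} solved Laplacian systems in $n^{o(1)}(\sqrt n+D)$ CONGEST rounds and proved a lower bound of $\tilde\Omega(\sqrt n+D)$. Anagnostides et al.\ \cite{ALH22} obtained $n^{o(1)}D$ rounds on networks that exclude a fixed minor. Theorem~\ref{th:congest} replaces the factor $n^{o(1)}$ by a polylogarithm in both bounds.

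\section{Overview of our techniques}

\subsection{Brief background on resistance embeddings}

Spielman and Srivastava start from the identity $L^+=\sum_f g_fg_f^T$. Here $g_f$ is the suitably scaled potential of a current sent between the endpoints of the edge $f$, and we call it a \emph{dipole}. They compress the $m$ dipoles by a random projection. We instead write each dipole exactly, up to an additive constant, as a combination of functions that overlap very little. These functions are the columns of $Z$, and the coefficients form a matrix $T$.

\subsection{The sparse preconditioner: the main idea}

View the dipoles together as a map of the vertices into $\ell_1$, and let the length of an edge be the distance between the images of its endpoints. The localization theorem of Schild, Rao and Srivastava \cite{SRS18} says that these lengths are small in mean square. We decompose the graph into clusters of low diameter at every length scale, and place a Lipschitz bump on each cluster. Telescoping over the scales expands all the dipoles in products of bumps, and bounds the $\ell_1$ norm of every row of $T$.

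To control the spectral norm of $T$, we also need a bound on its columns. We get one only on average. However, different dipoles need not use the same bumps. We keep the half of the dipoles whose columns are good, and repeat with new lengths for the other half. After $O(\log m)$ rounds every dipole has been expanded, and even the entrywise absolute value of $T$ has polylogarithmic norm.

Several ingredients come from earlier work. Partitions of unity built from random decompositions are due to Lee and Naor \cite{LN05}. The telescoping expansion is the transpose of the $\ell_1$ oblivious routing of Rozho\v{n} et al.\ \cite{RGHZL22}; see also \cite{ZGY22}. Goranci et al.\ \cite{GHR24} used $\ell_1$ sketches to estimate the loads of electrical flows. Our contribution is to apply the expansion in the metric of the dipoles, and to turn its $\ell_1$ guarantee into a spectral one by halving.

\subsection{From the preconditioner to accuracy $1\pm\epsilon$}

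The expansion gives $L^+=ZMZ^T$ on vectors that sum to zero, where $M=TT^T$. The matrix $M$ is dense, but its rows satisfy a weighted $\ell_1$ bound. We sample its entries independently, as in \cite{AM07}, with probabilities that take the weights into account. Each surviving entry is assigned to its index of smaller weight, and no index receives many. This gives $X$ and $Y$.

A resistance query involves only $\tO(1)$ entries of $M$. The same $\ell_1$ bound lets us recover every entry by hashing, as was done for expanders in \cite{DKS23}.

\subsection{The distributed solver}

Building $Z$ requires a solver, and $Z$ in turn gives a solver for any graph within a factor of two. We can therefore pass from a spanning tree to the input graph through $O(\log n)$ intermediate graphs. Koutis, Levin and Peng \cite{KLP12} use a sequence of this kind to carry a sparsifier from one graph to the next. Every bump has connected support, so applying $Z$ only requires sums over connected sets.

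\section{Background on spectral graph theory and sketching}

\subsection{The Laplacian and its dipoles}

Let $G=(V,E,w)$ be a connected simple graph with $n\ge2$ vertices, $m$ edges and weights in $[1,U]$. We count arithmetic operations on real numbers and assume $1/n\le\epsilon\le1/2$. ``With high probability'' means with probability $1-n^{-c}$ for any prescribed constant $c$. A quantity is \emph{polynomially bounded} if it is at most $(nU)^{O(1)}$. We write $|A|$ for the entrywise absolute value of a matrix and $\|\cdot\|$ for the Euclidean or spectral norm. Inequalities between vectors are entrywise.

Let $\chi_i$ denote a standard basis vector. Let $\nabla$ be the $m\times n$ matrix whose row for the edge $e=(u,v)$ is $\sqrt{w_e}\,(\chi_u-\chi_v)^T$. Then $L=\nabla^T\nabla$, and we put $\|x\|_L=\|\nabla x\|$. A vector $b$ is \emph{balanced} if $\one^Tb=0$. The effective resistance between $u$ and $v$ is
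$$R(u,v)=(\chi_u-\chi_v)^TL^+(\chi_u-\chi_v).$$
The dipole of an edge $f$ is $g_f=L^+\nabla^T\chi_f$. For balanced $b$ and $b'$,
\begin{equation}\label{eq:dipoles}
(\nabla L^+b)_f=g_f^Tb,\qquad b^TL^+b'=(\nabla L^+b)^T(\nabla L^+b').
\end{equation}
Column $f$ of the matrix $\Pi=\nabla L^+\nabla^T$ is $\nabla g_f$.

\begin{lemma}[Localization {\cite[Theorem 1.5]{SRS18}}]\label{lem:srs}
For every weighted graph, $\|\,|\Pi|\,\|\le\alpha$, where $1\le\alpha=O(\log^2n)$.
\end{lemma}

\subsection{Solvers and $\ell_1$ sketches}

Given a balanced $b$, a vector $x$ with $\|x-L^+b\|_L\le\delta\|L^+b\|_L$ can be found in $\tO(m\log(1/\delta))$ time \cite{ST04,KMP11}. All our right-hand sides have polynomially bounded entries, and all resistances are at most $n$. So in $\tO(m)$ time we obtain every difference between two entries of $L^+b$ within any prescribed additive error $(nU)^{-c}$. We call this computation a \emph{solve}.

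\begin{lemma}[Indyk \cite{Ind06}]\label{lem:cauchy}
Let $F$ be a matrix with $n^{O(1)}$ rows, and let $a_i$ be the $\ell_1$ norm of row $i$. Multiply $F$ by $O(\log n)$ vectors of independent standard Cauchy variables. With high probability, for every $i$, the median absolute value of the $i$th entries of the products is within $1\pm\frac14$ of $a_i$.
\end{lemma}

The Cauchy variables we draw are polynomially bounded with high probability. If the products are known within additive error $\zeta/3$, then shifting and scaling the medians gives estimates with
\begin{equation}\label{eq:estimate}
a_i\le\hat a_i\le2a_i+\zeta .
\end{equation}

\subsection{Padded partitions and matrix concentration}

Given positive edge lengths $\ell$, let $\dist$ be the shortest-path distance. A \emph{cluster} is a vertex set $C$ that induces a connected subgraph, together with a center $z_C\in C$.

\begin{lemma}[Exponential shifts \cite{MPX13,MPVX15}]\label{lem:mpx}
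Given $\Delta>0$, one can sample a partition of $V$ into clusters in $\tO(m)$ time, with the following properties. With high probability, every vertex is within distance $\Delta$ of its center. For $r=\Delta/O(\log n)$ and each fixed $v$, with probability at least $1/2$ the cluster of $v$ contains all vertices at distance less than $r$ from $v$.
\end{lemma}

\begin{lemma}[Matrix Bernstein \cite{Tro12}]\label{lem:bernstein}
Let $E_k$ be independent symmetric $N\times N$ matrices with mean zero, $\|E_k\|\le a$ and $\|\sum_k\mathbb{E}E_k^2\|\le\nu$. Then
$$\Pr\Big[\Big\|\sum_kE_k\Big\|\ge\eta\Big]\le2N\exp\Big(-\frac{\eta^2}{2\nu+2a\eta/3}\Big).$$
\end{lemma}

\subsection{From SDD matrices to Laplacians}\label{sec:sdd}

A symmetric matrix $A$ is SDD if each excess $A_{uu}-\sum_{v\ne u}|A_{uv}|$ is nonnegative. We scale $A$ so that its nonzero excesses and the absolute values of its nonzero off-diagonal entries lie in $[1,U]$. We may assume that $A$ has no zero row.

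We recall Gremban's reduction \cite{Gre96}. Take two vertices $u^+,u^-$ for each index $u$, and one more vertex $0$. A negative entry $A_{uv}$ gives the edges $u^+v^+$ and $u^-v^-$. A positive entry gives $u^+v^-$ and $u^-v^+$. These edges have weight $|A_{uv}|$. A nonzero excess at $u$ gives edges of that weight from $u^+$ and $u^-$ to $0$.

The resulting Laplacian $L$ satisfies $L(x,-x,0)=(Ax,-Ax,0)$. Hence, for $b$ in the range of $A$, the vector $\bar b=(b,-b,0)$ is balanced on every component, and $\bar b^TL^+\bar b=2b^TA^+b$. Suppose we factor each component separately. Combining the rows for $u^+$ and $u^-$ with coefficients $\pm1/\sqrt2$ then gives factors for $A$ with the same guarantee and at most twice as many nonzeros per row. So it suffices to prove Theorems~\ref{th:precond} and~\ref{th:main} for connected graphs.

\section{A sparse preconditioner in $\tO(m)$ time}

\subsection{Partitions of unity at all scales}

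\begin{definition}
A \emph{$\mu$-ladder} for the lengths $\ell$ consists of radii $0<\Delta_0<\dots<\Delta_J$, with $J\le\mu$ and $\Delta_{j+1}\le\mu\Delta_j$, and families of clusters $\cC_0,\dots,\cC_J$. Each cluster $C$ carries a function $\theta_C:V\to[0,1]$ that vanishes outside $C$. For every $j$ we require:
\begin{enumerate}
\item[(a)] $\sum_{C\in\cC_j}\theta_C=\one$, and $\cC_j$ is a union of at most $\mu$ subfamilies, each consisting of disjoint clusters;
\item[(b)] $\dist(z_C,v)\le\Delta_j$ for all $v\in C\in\cC_j$;
\item[(c)] $\sum_{C\in\cC_j}|\theta_C(u)-\theta_C(v)|\le\mu\ell_e/\Delta_j$ for every edge $e=(u,v)$.
\end{enumerate}
In addition, $\cC_0$ consists of the singletons and $\cC_J=\{V\}$.
\end{definition}

\begin{lemma}\label{lem:ladder}
Suppose that the lengths and their reciprocals are polynomially bounded. Then a $\mu$-ladder with $\mu=O(\log(nU))$ can be computed in $\tO(m)$ time. Its radii and their reciprocals are polynomially bounded.
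\end{lemma}

\begin{proof}
Let $\Delta_j=2^j\min_e\ell_e$, and stop at the first $J$ with $\Delta_J\ge n\max_e\ell_e$. The singletons with their indicator functions satisfy (a)--(c) for $j=0$. The cluster $V$ with $\theta_V=\one$ satisfies them for $j=J$.

For $0<j<J$, let $\cC_j$ consist of the clusters of $k=O(\log n)$ independent partitions from Lemma~\ref{lem:mpx}, with $\Delta=\Delta_j$. Set
$$\psi_C(v)=\min\{1,\ \dist(v,V\setminus C)/r\},\qquad \Psi=\sum_{C\in\cC_j}\psi_C,\qquad\theta_C=\psi_C/\Psi .$$
One run of Dijkstra's algorithm per partition, started from the edges between clusters, computes the $\psi_C$. By a Chernoff bound, $\Psi\ge k/4$ everywhere with high probability. Properties (a) and (b) follow.

Each $\psi_C$ is $(1/r)$-Lipschitz, and an edge meets at most two clusters of each partition. Therefore, for $e=(u,v)$,
\begin{equation}\label{eq:normalize}
\sum_C|\theta_C(u)-\theta_C(v)|\le\frac{\sum_C|\psi_C(u)-\psi_C(v)|+|\Psi(u)-\Psi(v)|}{\Psi(u)}\le\frac{4k\,\ell_e}{r\,\Psi(u)} .
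\end{equation}
The right side is at most $16\ell_e/r=O(\log n)\,\ell_e/\Delta_j$, which gives (c).
\end{proof}

\subsection{Expanding a function along a ladder}

Fix a $\mu$-ladder. We introduce an index $i$ for each choice of $j<J$, clusters $C\in\cC_j$ and $C'\in\cC_{j+1}$, and a connected component $K_i$ of the subgraph induced by $C\cap C'$. Define
$$\phi_i=\theta_C\,\theta_{C'}\,\one_{K_i},\qquad p_i=z_C,\qquad q_i=z_{C'},\qquad d_i=2\Delta_{j+1},$$
where functions are multiplied pointwise. Group the sets $K_i$ by $j$ and by the subfamilies containing $C$ and $C'$. This gives at most $\mu^3$ \emph{layers}, each consisting of disjoint connected sets. In particular, every vertex lies in at most $\mu^3$ of the $K_i$. For $\mu=\tO(1)$, all these objects can be computed in $\tO(m)$ time.

\begin{lemma}\label{lem:expand}
\begin{enumerate}
\item[(i)] For every $x\in\mathbb{R}^V$, the vector $x-\sum_i\big(x(p_i)-x(q_i)\big)\phi_i$ is constant.
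\item[(ii)] $\dist(p_i,q_i)\le d_i$ for every $i$.
\item[(iii)] $\sum_id_i^2\,\|\nabla\phi_i\|^2\le16\mu^5\sum_ew_e\ell_e^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_j=\sum_{C\in\cC_j}x(z_C)\theta_C$. Then $x_0=x$, and $x_J$ is constant. By (a),
$$x_j-x_{j+1}=\sum_{C\in\cC_j}\ \sum_{C'\in\cC_{j+1}}\big(x(z_C)-x(z_{C'})\big)\,\theta_C\theta_{C'} .$$
Splitting each product over the components of $C\cap C'$ and summing over $j$ gives (i). Part (ii) follows from (b), because $C$ and $C'$ share a vertex.

For (iii), fix an edge $e=(u,v)$ and a level $j$. The edge meets at most one component of each $C\cap C'$. So the sum of $|\phi_i(u)-\phi_i(v)|$ over the indices of level $j$ equals
$$\sum_{C,C'}\big|\theta_C(u)\theta_{C'}(u)-\theta_C(v)\theta_{C'}(v)\big|\le\sum_{C,C'}\Big(|\theta_C(u)-\theta_C(v)|\,\theta_{C'}(u)+\theta_C(v)\,|\theta_{C'}(u)-\theta_{C'}(v)|\Big).$$
By (a) and (c), this is at most $2\mu\ell_e/\Delta_j$. At this level $d_i\le2\mu\Delta_j$. Hence the level contributes at most $(4\mu^2\ell_e)^2$ to $\sum_id_i^2(\phi_i(u)-\phi_i(v))^2$. Summing over at most $\mu$ levels, and then over the edges with their weights, gives (iii).
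\end{proof}

\subsection{Expanding half of the dipoles}

The next lemma is the main step.

\begin{lemma}[Halving]\label{lem:half}
There are $\mu=O(\log(nU))$ and $\Gamma=O(\mu^5\alpha^2)$ with the following property. Given a nonempty $S\subseteq E$, in $\tO(m)$ time we can find a subset $S'\subseteq S$ with $|S'|\ge|S|/2$, vectors $z_i\in\mathbb{R}^V$, numbers $h_i>0$, and an implicit description of coefficients $T_{if}$, such that:
\begin{enumerate}
\item[(i)] $\|\nabla z_i\|\le1$, and at each vertex at most $\mu^3$ of the $z_i$ are nonzero;
\item[(ii)] $g_f-\sum_iT_{if}z_i$ is constant for every $f\in S'$;
\item[(iii)] $\sum_{f\in S'}|T_{if}|\le h_i$ for every $i$, and $\sum_ih_i|T_{if}|\le\Gamma$ for every $f\in S'$.
\end{enumerate}
Multiplying a vector by $T$ or $T^T$ takes one solve and $\tO(m)$ further time.
\end{lemma}

\begin{proof}
\emph{The lengths.} For $e=(u,v)$, let
$$\ell^*_e=\sum_{f\in S}|g_f(u)-g_f(v)|=w_e^{-1/2}\,(|\Pi|\one_S)_e .$$
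By Lemma~\ref{lem:srs}, $\sum_ew_e(\ell_e^*)^2=\|\,|\Pi|\one_S\|^2\le\alpha^2|S|$. The numbers $\ell^*_e$ are the $\ell_1$ norms of the rows of $\diag(w)^{-1/2}\,\Pi\diag(\one_S)$. So $O(\log n)$ solves estimate them as in \eqref{eq:estimate}, with $\zeta=(mU)^{-1/2}$. Round each estimate up to a positive integer multiple $\ell_e$ of $\zeta$. Then $\ell_e^*\le\ell_e\le2\ell_e^*+2\zeta$, and
\begin{equation}\label{eq:lengths}
\sum_ew_e\ell_e^2\le8\alpha^2|S|+8\le16\alpha^2|S| .
\end{equation}
In particular, Lemma~\ref{lem:ladder} applies to $\ell$.

\emph{The expansion.} Build the ladder and the functions $\phi_i$. There are at most $N_0=\mu^3n$ of them. For $f\in S$, put
$$t_i=\|\nabla\phi_i\|+\frac1{d_i\sqrt{N_0}},\qquad z_i=\frac{\phi_i}{t_i},\qquad h_i=d_it_i,\qquad T_{if}=t_i\big(g_f(p_i)-g_f(q_i)\big).$$
The second term of $t_i$ ensures that $t_i$, $h_i$ and their reciprocals are polynomially bounded. Property (i) is immediate, and (ii) holds for all $f\in S$ by Lemma~\ref{lem:expand}(i).

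The products have the claimed cost. For $y$ supported on $S$, we have $(Ty)_i=t_i(x(p_i)-x(q_i))$, where $x=L^+\nabla^Ty$. Likewise, $T^Ty$ is the restriction to $S$ of
\begin{equation}\label{eq:transpose}
\nabla L^+\sum_it_iy_i\,(\chi_{p_i}-\chi_{q_i}).
\end{equation}

\emph{The rows.} Apply the triangle inequality along a shortest path from $p_i$ to $q_i$. Since $\ell\ge\ell^*$, Lemma~\ref{lem:expand}(ii) gives
\begin{equation}\label{eq:rows}
\sum_{f\in S}|T_{if}|\le t_i\dist(p_i,q_i)\le h_i .
\end{equation}

\emph{The columns.} Let $c_f=\sum_ih_i|T_{if}|$. By \eqref{eq:rows}, Lemma~\ref{lem:expand}(iii) and \eqref{eq:lengths},
$$\sum_{f\in S}c_f\le\sum_ih_i^2\le2\sum_id_i^2\|\nabla\phi_i\|^2+2\le\gamma|S|,\qquad\text{where }\gamma=514\mu^5\alpha^2 .$$
The $c_f$ are the $\ell_1$ norms of the rows of $T^T\diag(h)$. So $O(\log n)$ solves give estimates with $c_f\le\hat c_f\le2c_f+1$. Let $S'$ consist of the edges whose estimate is at most twice the average estimate. Markov's inequality gives $|S'|\ge|S|/2$. Every $f\in S'$ has $c_f\le2(2\gamma+1)\le6\gamma$. We discard the other columns of $T$ and take $\Gamma=6\gamma$.
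\end{proof}

\subsection{The preconditioner}

Apply Lemma~\ref{lem:half} to $S=E$, then to the edges not yet expanded, and so on. This ends after at most $1+\log_2m$ rounds. Let $Z$ have as its columns the vectors $z_i$ from all rounds, omitting any that are zero. Collect the corresponding $h_i$ in a vector $h$ and the coefficients in a matrix $T$. Here $T_{if}=0$ unless $f$ was expanded in the round that created $i$.

Each row of $Z$ has at most $\sigma=\mu^3(1+\log_2m)$ nonzeros, so $Z$ has $N\le\sigma n$ columns. Both $\sigma$ and $\Gamma$ are $\tO(1)$. A product with $T$ or $T^T$ takes $\tO(m)$ time.

\begin{lemma}\label{lem:factor}
Let $M=TT^T$. For all balanced $b$ and $b'$,
\begin{align}
b^TL^+b'&=(Z^Tb)^TM\,(Z^Tb'),\label{eq:exact}\\
\Gamma^{-1}\,b^TL^+b&\le\|Z^Tb\|^2\le2\sigma\,b^TL^+b.\label{eq:frame}
\end{align}
Moreover,
\begin{equation}\label{eq:schur}
|M|\,h\le\Gamma h .
\end{equation}
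\end{lemma}

\begin{proof}
A balanced vector is orthogonal to constants. So Lemma~\ref{lem:half}(ii) gives $g_f^Tb=(T^TZ^Tb)_f$ for every edge $f$. With \eqref{eq:dipoles}, this proves \eqref{eq:exact}.

Lemma~\ref{lem:half}(iii) says that $|T|\one\le h$ and $|T|^Th\le\Gamma\one$. Hence $|M|h\le|T||T|^Th\le\Gamma h$, which is \eqref{eq:schur}. The same two bounds and the Cauchy--Schwarz inequality give
$$\|Ty\|^2\le\sum_ih_i\sum_f|T_{if}|\,y_f^2\le\Gamma\|y\|^2 .$$
So $\|M\|\le\Gamma$, and \eqref{eq:exact} yields the left inequality of \eqref{eq:frame}.

Each row of $\nabla Z$ has at most $2\sigma$ nonzeros, and each column has norm at most $1$. By Cauchy--Schwarz in each row, $\|\nabla Zy\|^2\le2\sigma\|y\|^2$ for all $y$. Finally, $Z^Tb=(\nabla Z)^T\nabla L^+b$ and $\|\nabla L^+b\|^2=b^TL^+b$. This proves the right inequality.
\end{proof}

Scaling $Z$ by $\sqrt\Gamma$ and applying Section~\ref{sec:sdd}, we obtain the first theorem.

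\begin{theorem}\label{th:precond}
Let $A$ be an SDD matrix with $m$ nonzeros. In $\tO(m)$ time we can compute a matrix $Z$ with $\tO(1)$ nonzeros in each row such that, for all $b$ in the range of $A$,
$$b^TA^+b\le b^TZZ^Tb\le\tO(1)\cdot b^TA^+b .$$
\end{theorem}

\section{The $(1\pm\epsilon)$ factorization}

\subsection{Sampling the middle matrix}

We return to the unscaled $Z$ of Lemma~\ref{lem:factor}. A row of $M$ with large $h_i$ may contain many small entries that matter collectively, so we do not try to make every row sparse. It is enough to make one triangle of the matrix sparse.

\begin{lemma}\label{lem:sample}
Let $M$ be a symmetric $N\times N$ matrix with $N\le n^{O(1)}$. Suppose that $|M|h\le\Gamma h$, where $h>0$ and $\Gamma\ge1$, and let $0<\eta<1$. In $\tO(N^2)$ time we can find a matrix $K$ with $O(\Gamma^2\eta^{-2}\log n)$ nonzeros in each row such that $\|K+K^T-M\|\le\eta$.
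\end{lemma}

\begin{proof}
Order the indices so that $h_1\le\dots\le h_N$. Let $\rho=c\,\Gamma\eta^{-2}\log n$ for a large constant $c$. Put $K_{ii}=M_{ii}/2$, and put $K_{ij}=0$ for $i>j$. Independently for each $i<j$, set $K_{ij}=M_{ij}/\pi_{ij}$ with probability
$$\pi_{ij}=\min\{1,\ \rho\,|M_{ij}|\,h_j/h_i\},$$
and set $K_{ij}=0$ otherwise. The expected number of off-diagonal nonzeros in row $i$ is at most $\rho(|M|h)_i/h_i\le\rho\Gamma$. By a Chernoff bound, every row has $O(\rho\Gamma)$ nonzeros with high probability.

The error $K+K^T-M$ is the sum of the independent mean-zero matrices
$$E_{ij}=(K_{ij}-M_{ij})(\chi_i\chi_j^T+\chi_j\chi_i^T),\qquad i<j .$$
Only terms with $0<\pi_{ij}<1$ are nonzero. For these terms,
$$\|E_{ij}\|\le\frac{|M_{ij}|}{\pi_{ij}}=\frac{h_i}{\rho h_j}\le\frac1\rho,\qquad \mathbb{E}E_{ij}^2\preceq\frac{|M_{ij}|\,h_i}{\rho\,h_j}\,(\chi_i\chi_i^T+\chi_j\chi_j^T).$$
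The sum of the variance bounds is diagonal. Its $k$th entry is at most
$$\frac1\rho\sum_{l\ne k}|M_{kl}|\,\frac{\min\{h_k,h_l\}}{\max\{h_k,h_l\}}\le\frac1\rho\sum_l|M_{kl}|\,\frac{h_l}{h_k}\le\frac\Gamma\rho .$$
Lemma~\ref{lem:bernstein} now bounds the error by $\eta$ with high probability.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $A$ be an $n\times n$ SDD matrix with $m$ nonzeros. In $\tO(mn)$ time we can compute matrices $X$ and $Y$, with $\tO(1/\epsilon^2)$ nonzeros in each row, such that $XY^T$ is symmetric and
$$(1-\epsilon)\,b^TA^+b\le b^TXY^Tb\le(1+\epsilon)\,b^TA^+b$$
for all $b$ in the range of $A$.
\end{theorem}

\begin{proof}
By Section~\ref{sec:sdd}, we may take $A=L$. Let $\eta=\epsilon/(4\sigma)$. Compute the $N=\tO(n)$ columns of $M$ by products with $T^T$ and $T$, and symmetrize the result. This takes $\tO(mn)$ time. The solves introduce only inverse polynomial errors, and the ratios $h_i/h_j$ are polynomially bounded. So we can ensure that the computed matrix $M'$ satisfies $\|M'-M\|\le\eta$ and, by \eqref{eq:schur}, $|M'|h\le2\Gamma h$.

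Apply Lemma~\ref{lem:sample} to $M'$, and define the block matrices
$$X=\begin{pmatrix}ZK&Z\end{pmatrix},\qquad Y=\begin{pmatrix}Z&ZK\end{pmatrix}.$$
A row of $ZK$ is a combination of at most $\sigma$ rows of $K$, so it has $\tO(1/\epsilon^2)$ nonzeros. The product $XY^T=Z(K+K^T)Z^T$ is symmetric. For balanced $b$, \eqref{eq:exact} and \eqref{eq:frame} give
$$|b^TXY^Tb-b^TL^+b|\le2\eta\,\|Z^Tb\|^2\le4\sigma\eta\;b^TL^+b=\epsilon\,b^TL^+b .\qedhere$$
\end{proof}

\begin{corollary}\label{cor:local}
After $\tO(mn)$ preprocessing, starting from $b=0$, we can change one entry of $b$ or report one entry of $x=XY^Tb$ in $\tO(1/\epsilon^2)$ worst-case time. Whenever $b$ is in the range of $A$,
$$\|x-A^+b\|_A\le\epsilon\|A^+b\|_A .$$
\end{corollary}

\begin{proof}
Store $Y^Tb$. An update adds a multiple of one row of $Y$ to it, and a query multiplies it by one row of $X$. By Theorem~\ref{th:main}, the symmetric matrix $A^{1/2}XY^TA^{1/2}$ is within $\epsilon$, in spectral norm, of the projection onto the range of $A$. Applying it to $(A^+)^{1/2}b$ gives the error bound.
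\end{proof}

For a Laplacian and any vertex set $B$, the form $b^TL^+b$ on balanced vectors supported in $B$ is that of the pseudoinverse of the Schur complement onto $B$. So the rows of $X$ and $Y$ indexed by $B$ approximate this pseudoinverse with $\tO(|B|/\epsilon^2)$ nonzeros. This holds for all $B$ simultaneously.

Finally, the number of factors cannot be reduced.

\begin{lemma}\label{lem:lower}
There is a tridiagonal SDD matrix $A$ such that every symmetric $P$ with $A^{-1}\preceq P\preceq\kappa A^{-1}$ has at least $n^2/(8\kappa)$ nonzeros.
\end{lemma}

\begin{proof}
Let $A$ be the Laplacian of the unit path on $1,\dots,n$, plus $\chi_1\chi_1^T$. Then $(A^{-1})_{ij}=\min\{i,j\}$. Suppose that $P$ is diagonal on a set $B$ of indices larger than $n/2$. Then
$$|B|^2n/2\le\one_B^TP\one_B=\sum_{i\in B}P_{ii}\le\kappa n|B|,$$
so $|B|\le2\kappa$. By Tur\'an's theorem, $P$ has at least $(n/2)^2/(2\kappa)$ nonzeros among these indices, counting the diagonal.
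\end{proof}

\section{The $\tO(m/\epsilon)$ time algorithm for effective resistances}

For resistance queries, we only need each entry of $M$ within an additive error. This can be arranged without forming $M$, using a weighted version of the count-min sketch \cite{CM05}.

\begin{lemma}\label{lem:entries}
Let $(nU)^{-O(1)}\le\eta<1$. In $\tO(m/\eta)$ time we can compute $\tO(n/\eta)$ numbers from which any entry of $M$ can be recovered, within additive error $\eta$, in $\tO(1)$ time.
\end{lemma}

\begin{proof}
Let $s=\lceil8\Gamma/\eta\rceil$. Assign each index $j$ an independent uniform bucket $\beta(j)\in\{1,\dots,s\}$. For each bucket $a$, compute and store
$$y^{(a)}=M\sum_{j:\,\beta(j)=a}h_j\chi_j .$$
This takes $s$ products with $T^T$ and $T$.

To estimate $M_{ij}$, we may assume $h_i\le h_j$, since $M$ is symmetric. The estimate is $y_i^{(\beta(j))}/h_j$. Its error is the sum of $M_{ik}h_k/h_j$ over the indices $k\neq j$ in the bucket of $j$. By \eqref{eq:schur}, the expected absolute error is at most
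$$\frac1s\sum_k|M_{ik}|\frac{h_k}{h_j}\le\frac{\Gamma h_i}{s\,h_j}\le\frac\eta8 .$$
So the error is at most $\eta/2$ with probability at least $3/4$. With high probability, the median of $O(\log n)$ independent repetitions has error at most $\eta/2$ for all pairs $i,j$. We make the solves accurate enough to add at most $\eta/2$ more.
\end{proof}

\begin{theorem}\label{th:oracle}
For every connected weighted graph, we can build in $\tO(m/\epsilon)$ time a data structure of $\tO(n/\epsilon)$ numbers that returns $R(u,v)$ within a factor of $1\pm\epsilon$, for any $u$ and $v$, in $\tO(1)$ time. In particular, the effective resistances of all edges can be approximated in $\tO(m/\epsilon)$ time.
\end{theorem}

\begin{proof}
Store $Z$, $h$ and the output of Lemma~\ref{lem:entries} with $\eta=\epsilon/(4\sigma^2)$. Given $u$ and $v$, form $y=Z^T(\chi_u-\chi_v)$, which has at most $2\sigma$ nonzeros. By \eqref{eq:exact}, $R(u,v)=y^TMy$. We evaluate this expression with the estimated entries of $M$, in $\tO(\sigma^2)$ time. By \eqref{eq:frame}, the error is at most
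$$\eta\|y\|_1^2\le2\sigma\eta\,\|y\|^2\le4\sigma^2\eta\,R(u,v)=\epsilon R(u,v).\qedhere$$
\end{proof}

\section{The $\tO(\sqrt n+D)$ round solver}

In the CONGEST model, the graph $G$ is also the communication network, and each edge carries $O(\log n)$ bits per round. Each vertex knows its incident weights and its entry of $b$. These are $O(\log n)$-bit numbers, so $U\le n^{O(1)}$. Let $D$ be the unweighted diameter. Put $Q=\sqrt n+D$ in general, and $Q=D$ if $G$ excludes a fixed minor.

\subsection{Two distributed primitives}

\begin{lemma}[Aggregation \cite{GH16,GH21}]\label{lem:aggregate}
In $\tO(Q)$ rounds, the connected components of a given subgraph can each elect a leader and learn the sum of values held by their vertices.
\end{lemma}

The second primitive is what Rozho\v{n} et al.\ call \emph{distance structures}. They compute these at all scales in the course of their shortest-path algorithm.

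\begin{lemma}[Distance structures \cite{RGHZL22}]\label{lem:structures}
Let the lengths be integers in $[1,n^{O(1)}]$. In $\tO(Q)$ rounds one can compute the following for each scale $\Delta$ in a geometric sequence of ratio $\tO(1)$ that starts at $\tO(1)$ and reaches the weighted diameter:
\begin{itemize}
\item $O(\log n)$ families of disjoint clusters, each cluster having radius at most $\Delta$ about its center;
\item for each cluster $C$, a $1$-Lipschitz function $\omega_C\ge0$ that vanishes outside $C$.
\end{itemize}
Every vertex $v$ has $\omega_C(v)\ge r$ for some $C$, where $r=\Delta/\tO(1)$. Each vertex knows its clusters and its values of the $\omega_C$.
\end{lemma}

Set $\psi_C=\min\{1,\omega_C/r\}$ and normalize as in Lemma~\ref{lem:ladder}. Now $\Psi\ge1$, so \eqref{eq:normalize} gives property (c) with $\mu=\tO(1)$. Adding the singletons at the bottom and $V$ at the top gives a $\mu$-ladder. Lemmas~\ref{lem:expand}, \ref{lem:half} and \ref{lem:factor} hold with this value of $\mu$, by the same proofs.

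\begin{lemma}\label{lem:distributed}
If a solve takes $\tO(Q)$ rounds, then the matrix $Z$ of Lemma~\ref{lem:factor} can be built in $\tO(Q)$ rounds. Afterwards, multiplication by $ZZ^T$ takes $\tO(Q)$ rounds and needs no solves.
\end{lemma}

\begin{proof}
We go through one round of Lemma~\ref{lem:half}.

To estimate the lengths, each edge of $S$ draws its Cauchy variables. Products with $\nabla$ and $\nabla^T$ need only communication between neighbors. The lengths are polynomially bounded integer multiples of $\zeta$, so Lemma~\ref{lem:structures} supplies the ladder.

The sets $K_i$ form $\tO(1)$ layers of disjoint connected sets. In each layer, Lemma~\ref{lem:aggregate} identifies the sets, elects their leaders and computes the norms $\|\nabla\phi_i\|$. Every vertex of $K_i$ then knows $h_i$ and its own entry of $z_i$.

To estimate the $c_f$, the leader of $K_i$ draws the Cauchy variables for the index $i$. This leader lies in both clusters whose centers are $p_i$ and $q_i$. So the sum in \eqref{eq:transpose} can be assembled at the centers, with one aggregation for each subfamily of the ladder. A solve completes the product. One global aggregation gives the average estimate, which determines $S'$.

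There are $O(\log m)$ such rounds. Finally, computing $Z^Tb$ takes one aggregation per layer. Each vertex then knows the entries of $Z^Tb$ that it needs to compute its entry of $ZZ^Tb$.
\end{proof}

\subsection{Removing the assumed solver}

\begin{theorem}\label{th:congest}
Let $b$ be balanced and let $c$ be a constant. In $\tO(\sqrt n+D)$ CONGEST rounds, the vertices can compute the entries of a vector $x$ with
$$\|x-L^+b\|_L\le n^{-c}\|L^+b\|_L .$$
If $G$ excludes a fixed minor, $\tO(D)$ rounds suffice.
\end{theorem}

\begin{proof}
Suppose that a symmetric matrix $P$ satisfies $L^+/\kappa\preceq P\preceq L^+$ on balanced vectors. Then the step $x\leftarrow x+P(b-Lx)$ reduces the error in $\|\cdot\|_L$ by a factor of $1-1/\kappa$. Hence a solve takes $O(\kappa\log n)$ products with $P$ and $L$.

Compute a breadth-first tree, and let $L_{\rm tree}$ be its Laplacian with the original weights. Let $L_t$ be the Laplacian obtained from $G$ by multiplying the weights of all other edges by $\min\{1,2^t/(mnU)\}$. Then $L_t\preceq L_{t+1}\preceq2L_t$, and $L_t=L$ for some $t=O(\log n)$. After rescaling, all these graphs have polynomially bounded weights.

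In $L_0$, each non-tree edge has weight at most $1/(mn)$, and its endpoints have resistance at most $n$ in the tree. Thus $L_{\rm tree}\preceq L_0\preceq2L_{\rm tree}$. We can apply $L_{\rm tree}^+$, up to an additive constant, in $O(D)$ rounds: subtree sums give the currents, and a pass down from the root gives the potentials. Using $P=L_{\rm tree}^+/2$, a solve with $L_0$ takes $\tO(Q)$ rounds.

Given a solver for $L_t$, build its matrix $Z$ by Lemma~\ref{lem:distributed}. By \eqref{eq:frame}, the matrix $P=ZZ^T/(4\sigma)$ satisfies
$$L_{t+1}^+/(4\sigma\Gamma)\preceq P\preceq L_{t+1}^+$$
on balanced vectors. So a solve with $L_{t+1}$ takes $\tO(Q)$ rounds. This solver uses only the stored $Z$ and does not call the previous solver. The costs of the $O(\log n)$ stages therefore add, for a total of $\tO(Q)$.

It remains to account for message lengths. All quantities are polynomially bounded, and we divide only by quantities that are at least $n^{-O(1)}$. Each solve consists of $\tO(1)$ linear steps of polynomially bounded norm, so fixed-point numbers with $\tO(1)$ bits keep its error inverse polynomial. The estimates \eqref{eq:estimate} tolerate such errors. Rounding the entries of $Z$ to this precision changes \eqref{eq:frame} by at most a constant factor, because the nonzero eigenvalues of $L_t^+$ are at least $n^{-O(1)}$. The longer numbers cost a further factor of $\tO(1)$ in rounds.
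\end{proof}

The same induction can be run sequentially with Lemma~\ref{lem:ladder}. It gives a nearly-linear time solver that uses neither sparsifiers nor low-stretch trees.

\section{Final Remarks}

Our results leave three gaps. First, the $(1\pm\epsilon)$ factorization takes $\tO(mn)$ time to build, although the preconditioner and the resistance oracle take nearly-linear time. The obstacle is to sample the rows of $M$ independently without forming them.

Second, that factorization has the form $XY^T$. We do not know whether accuracy $1\pm\epsilon$ is possible in the form $ZZ^T$ with equally sparse rows.

Third, the powers of the logarithm are large, and they involve the weight ratio $U$. We have not tried to optimize them. It would be interesting to know whether $O(\log n)$ nonzeros per row suffice for a constant-factor approximation.

\end{document}
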